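\documentclass[10pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\tr}{tr}

\title{Finding and Counting Shortest Disjoint Paths in Planar Graphs with an FPT Algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
In the Shortest disjoint paths problem, also called Min-sum disjoint paths, $k$ prescribed vertex pairs of an undirected graph must be joined by vertex-disjoint paths of least total length.

We prove that the problem is fixed-parameter tractable in planar graphs. For $n$ vertices and integer edge lengths up to $L$, a shortest solution can be found deterministically in time $2^{O(k^2)}(nL)^{O(1)}$. The shortest solutions can be counted exactly in time $2^{O(k^3)}(nL)^{O(1)}$.

With freely placed terminals, fixed-parameter tractability was known only for rectangular grids. Our bound $2^{O(k^2)}$ equals the best one known for deciding whether a planar instance has any solution at all.

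The proof computes systems of closed curves that a shortest solution crosses only $2^{O(k)}\log(nL)$ times, and then applies a Pfaffian sieve whose cost is governed by this number of crossings.
\end{abstract}

\section{Introduction}

An instance of \emph{Shortest disjoint paths} consists of a simple undirected graph $G=(V,E)$, lengths $\ell\colon E\to\{1,\ldots,L\}$, and distinct \emph{terminals} $s_1,t_1,\ldots,s_k,t_k$. A \emph{solution} is the edge set of $k$ vertex-disjoint paths, the $i$th of which joins $s_i$ to $t_i$. It is \emph{shortest} if no solution has smaller total length.

\begin{theorem}\label{thm:find}
Given an instance on a planar graph with $n$ vertices, we can find a shortest solution, or report that there is no solution, in deterministic time $2^{O(k^2)}(nL)^{O(1)}$.
\end{theorem}

The exponent of $nL$ is an absolute constant, and nothing is assumed about vertex degrees or the positions of the terminals. Pilipczuk, Stamoulis, and W\l odarczyk~\cite{PSW} list even polynomial time for $k=3$ in planar graphs as open. As far as we know, the only earlier fixed-parameter algorithm with freely placed terminals is that of Mari, Mukherjee, Pilipczuk, and Sankowski~\cite{MMPS} for grids.

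\begin{theorem}\label{thm:count}
For the same instances, we can compute the number of shortest solutions in deterministic time $2^{O(k^3)}(nL)^{O(1)}$.
\end{theorem}

Known lower bounds leave little room to widen Thm.~\ref{thm:find}. The planar problem is NP-hard for unbounded $k$~\cite{Ly}. It is W[1]-hard in general graphs~\cite{Lo}, already in $1$-planar graphs, and in planar graphs if the paths only need to be edge-disjoint~\cite{CTW}.

Our running times are polynomial in $L$, not in $\log L$. For nonnegative lengths given in binary, rounding gives a $(1+\varepsilon)$-approximation in time $2^{O(k^2)}(n/\varepsilon)^{O(1)}$, apart from the arithmetic of the rounding itself. Guess the largest edge length $\ell_0$ in a shortest solution, delete all longer edges, and use the lengths $1+\lfloor n\ell(e)/(\varepsilon\ell_0)\rfloor$, or unit lengths if $\ell_0=0$.

\subsection{Bj\"orklund and Husfeldt's Result}

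Our starting point is the work of Bj\"orklund and Husfeldt~\cite{BH18} on planar graphs of maximum degree three. Their terminals form two sets $A$ and $B$, and each path must have both ends in the same set. They compute the length and number of the shortest path systems in time $2^{|A\cup B|}(nL)^{O(1)}$, by a signed sum of products of Pfaffians in which the unwanted systems cancel. Two sets can prescribe the pairs only when $k\leq2$.

We keep the idea of cancelling wrong pairings among Pfaffians, and carry it out for any number of prescribed pairs and any degrees. Trying all pairings inside $A$ and $B$ then solves their problem in every planar graph. On their own instances their algorithm is much faster than ours, and unlike ours it is parallel.

\subsection{Our Approach}

Irrelevant vertex arguments do not let us delete vertices when lengths matter, because rerouting may be expensive. They do give linear inequalities: inside a family of $2^{O(k)}$ nested cycles, a shortest solution has no more length than the cycles themselves. We study all fractional points that satisfy these inequalities. Such a point defines a metric on the dual graph in which terminal-free discs grow exponentially, and so have logarithmic radius. It follows that the terminals can be separated from each other by a hierarchy of curves that are short in this metric. An online learning procedure turns this into a list of curve systems that every shortest solution crosses few times on average. This is the main new step.

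Next we put $2\times2$ matrices on the edges, so that a Pfaffian records how a path system winds among the terminals. If there are at most $W$ crossings with our curves, only $W^{O(k)}$ topological types remain, up to spiralling around the curves. The spirals may be long, but full turns do not change the pairing. We sum over all numbers of turns algebraically and never enumerate them.

Several tools are borrowed. Kenyon~\cite{K} used $\mathrm{SL}_2$ connections and a theorem of Fock and Goncharov~\cite{FG} to extract topological types from determinants; see also Kenyon and Wilson~\cite{KW}. Lemma~\ref{lem:top} adapts the leading-coefficient argument of Charles and March\'e~\cite{CM}. We also use ball growing in the style of Leighton and Rao~\cite{LR}, and Zinkevich's online gradient descent~\cite{Z}. Covering an unknown solution by a computable family of decompositions resembles the pattern covering of Fomin et al.~\cite{FLM}.

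\subsection{Related Work}

For $k=2$ there is a randomized polynomial-time algorithm in general graphs~\cite{BH14}. Polynomial-time algorithms for various planar cases with the terminals on one or two faces appear in~\cite{CS,KS,DIKM,CD}.

Without lengths, Schrijver~\cite{Sc} solved the planar problem in time $n^{O(k)}$ by enumerating homology classes. Lokshtanov et al.~\cite{LMPSZ} reached $2^{O(k^2)}n^{O(1)}$. The dependence on $n$ has since become linear~\cite{COO}, also on surfaces~\cite{COW}, while $2^{O(k^2)}$ remains the best dependence on $k$.

In \emph{Disjoint shortest paths}, each path must by itself be a shortest path of $G$. This amounts to asking whether our optimum equals the sum of the $k$ distances. It is solved in planar graphs in time $2^{O(k\log k)}n^{O(1)}$, for arbitrary positive lengths~\cite{PSW}. That algorithm depends on the paths being geodesics, which ours need not be.

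\section{Algorithmic Results}

This section proves Thm.~\ref{thm:find}. Its two ingredients are Lemmas~\ref{lem:list} and~\ref{lem:sieve}.

\subsection{Notation}

The case $k=1$ is classical, so let $k\geq2$. If some pair is split between components, there is no solution. Otherwise we make $G$ connected by adding bridges, which no solution uses. We also move each terminal to a new pendant neighbour at distance $1$. This adds $2k$ to the length of every solution.

We identify multisets of edges with vectors in $\mathbf R^E$, and write $y(X)=y\cdot X$. The set of edges at a vertex $v$ is $\delta(v)$. Put $\Lambda=\ell(E)$.

Embed $G$ in the sphere. For each terminal, remove a small open disc, a \emph{hole}, whose closure meets $G$ only in that terminal. Call the resulting surface $\Sigma$. A \emph{pair of pants} is a sphere with three boundary curves. A \emph{pants decomposition} $\Gamma$ consists of $J=2k-3$ disjoint simple closed curves $\gamma_1,\ldots,\gamma_J$ that cut $\Sigma$ into pairs of pants.

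The curves we cut along avoid the vertices of $G$ and cross edges transversally. We store them by their overlay with $G$. The \emph{$y$-weight} of such a curve is the sum of $y(e)$ over its crossings with edges $e$. We write $c_\Gamma(e)$ for the number of times $\Gamma$ crosses $e$.

\subsection{Nested Cycles}

A \emph{nest} is a sequence of $q$ vertex-disjoint cycles $C_1,\ldots,C_q$ bounding closed discs $\Delta_1\subset\cdots\subset\Delta_q$ of the sphere, with no terminal in $\Delta_q$. We use the planar irrelevant vertex theorem of Adler et al.~\cite{AKK}, in the form stated by Mazoit~\cite[Thm.~1]{Ma}:

\begin{quote}
There is $q=2^{O(k)}$ such that, in a plane graph with at most $k$ terminal pairs, deleting a vertex in the interior of the disc $\Delta_1$ of a nest preserves the existence of a solution.
\end{quote}

Fix this $q$. An edge is \emph{inside} a nest if it lies in $\Delta_1$ and is not on $C_1$.

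\begin{lemma}\label{lem:nest}
Let $x$ be a shortest solution, or a shortest path between two terminals. If $I$ is the set of edges inside a nest $C_1,\ldots,C_q$, then
\begin{equation}\label{eq:nest}
\sum_{e\in I}\ell(e)x(e)\leq\sum_{i=1}^q\ell(C_i).
\end{equation}
\end{lemma}

\begin{proof}
In the union of $x$ and the cycles, subdivide every edge of $x\cap I$. Delete the new vertices one at a time. By the quoted theorem, the same pairs can still be joined disjointly, using only $x\setminus I$ and the cycles. These paths have total length at least $\ell(x)$, which gives~\eqref{eq:nest}.
\end{proof}

A \emph{lasso} at a face $F$ is a cycle of the dual graph that separates two terminals, together with a possibly trivial dual path from $F$ to the cycle. Put
\[
\rho=6q\lceil\log_2(\Lambda+1)\rceil+4.
\]

\begin{lemma}\label{lem:lasso}
Let $y\in[0,1]^E$ be rational, with $y(\delta(v))\leq3$ for all $v$. In polynomial time we can find either an inequality~\eqref{eq:nest} that $y$ violates by at least $1$, or a lasso of $y$-weight at most $2\rho+1$ at every face.
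\end{lemma}

\begin{proof}
Fix a face $F$ and measure distances from $F$ in the dual graph with lengths $y$. Two faces at a common vertex are within $3/2$ of each other, since we can walk the shorter way around the vertex.

Let $E_\rho$ be the set of edges both of whose sides have distance at most $\rho$. Take a shortest path tree on the faces at distance at most $\rho$. Every other dual edge from $E_\rho$ closes a fundamental cycle. If one of these cycles separates two terminals, that edge and the two tree paths to its ends form the required lasso. Assume that none does. We will find a violated inequality.

A cut of $G$ contained in $E_\rho$ is a sum modulo $2$ of these fundamental cycles, so it separates no terminals. Hence all terminals lie in one component $G_0$ of $G-E_\rho$. Each vertex of $G_0$ lies on a face at distance more than $\rho$. So all faces incident with $G_0$ have distance more than $\rho-2$.

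For real $r\in[0,\rho-2]$, the faces incident with $G_0$ therefore lie in one component $K_r$ of the dual subgraph induced by the faces at distance more than $r$. The faces outside $K_r$ also induce a connected dual subgraph, because the ball of radius $r$ is connected and every other component is adjacent to it. By planar duality, the edges between $K_r$ and the other faces form a cycle $C_r$ of $G$. The closed disc it bounds on the side of $F$ contains no terminal, and these discs increase with $r$.

Every edge of $C_r$ has one side at distance at most $r$ and the other at distance more than $r$. Thus $C_r$ and $C_{r'}$ share no vertex if $r'\geq r+2$. It follows that $C_r,C_{r+2},\ldots,C_{r+2q-2}$ is a nest for $0\leq r\leq\rho-2q$. Only polynomially many different nests arise in this way, and we test them all. Suppose none is violated by $1$ or more.

Let $\mu(r)$ be the sum of $\ell(e)y(e)$ over the edges with neither side in $K_r$. This function is nondecreasing and at most $\Lambda$. An edge $e$ lies on $C_r$ only for $r$ in an interval of length at most $y(e)$, and then both of its sides have distance at most $r+1$. Therefore
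\[
\int_a^b\ell(C_r)\,dr\leq\mu(b+1).
\]
In particular, $\mu(2)\geq1$. By our supposition, $\mu(r)\leq2\sum_{i=0}^{q-1}\ell(C_{r+2i})$. For $a+6q\leq\rho-2$, integrating this over $[a,a+4q]$ gives
\[
4q\,\mu(a)\leq2q\int_a^{a+6q-2}\ell(C_r)\,dr\leq2q\,\mu(a+6q).
\]
So $\mu$ at least doubles with each step of $6q$. Then $\mu(\rho-2)\geq\Lambda+1$, a contradiction.
\end{proof}

\subsection{Pants Decompositions with Few Crossings}

\begin{lemma}\label{lem:pants}
Let $y\in[0,1]^E$. Given a lasso of $y$-weight at most $2\rho+1$ at every face, we can find in time $2^{O(k)}n^{O(1)}$ a pants decomposition $\Gamma$ with
\[
c_\Gamma\cdot y\leq W_0:=2k\cdot20^{2k}(2\rho+1)
\qquad\text{and}\qquad c_\Gamma(E)\leq2^{O(k)}n.
\]
\end{lemma}

\begin{proof}
Start with the region bounded by $2k$ small curves, each surrounding one hole and crossing only its pendant edge. We split regions until all are pairs of pants.

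Consider a region $Y$ with at least four boundary curves, each of weight at most $w$, where $w\geq2\rho+1$. They bound disjoint discs $O_1,O_2,\ldots$ of the sphere outside $Y$, which together contain the terminals. We find a simple closed curve in $Y$ of weight at most $20w$ with at least two discs on each side.

The graph cuts the interior of $Y$ into cells. Choose a point $p$ in each cell and draw from $p$ the lasso of the face containing it. There are two cases.
\begin{itemize}
\item The lasso meets the boundary of $Y$. Follow it from $p$ until just before it first reaches a disc $O_i$, and add a parallel copy of the boundary of $O_i$.
\item The lasso stays in the interior of $Y$. Then its cycle has discs on both sides. If it has at least two on each side, we are done. Otherwise it cuts off a single disc $O_i$.
\end{itemize}
In both cases give $p$ the label $i$. We have a connected union $K_p$ of curves in the interior of $Y$, of weight at most $2w$, that contains $p$ and separates $O_i$ from all other discs. For every $i$, also take a point on a parallel copy of the boundary of $O_i$, label it $i$, and let its set $K_p$ be that copy.

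Since $Y$ is connected, two points $p,p'$ with different labels $i,j$ lie in equal or adjacent cells. Join them within $Y$, crossing at most one edge. Together with $K_p$ and $K_{p'}$, in general position, this gives a connected plane graph $K$ of weight at most $5w$. The face of $K$ containing $O_i$ contains no other of the discs, and the same holds for $O_j$.

Push the boundary walks of these two faces slightly into the faces. We get two simple closed curves of total weight at most $10w$. They bound disjoint discs that avoid $K$ and contain $O_i$ and $O_j$, respectively. Join these two discs by a simple path along $K$, of weight at most $5w$. The boundary of a thin neighbourhood of the two discs and the path has weight at most $20w$. It encloses $O_i$, $O_j$, and no other of the discs, as required.

After $2k-3$ splits we have a pants decomposition of the stated weight. The same estimates with unit weights give $c_\Gamma(E)\leq2^{O(k)}n$, since a lasso crosses each edge at most once. Each split takes time polynomial in the size of the overlay.
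\end{proof}

Fix a shortest path tree of $G$ rooted at $s_1$. Let $Q_1,\ldots,Q_{2k-1}$ be its paths to the other terminals, and let $T$ be their union. The tree $T$ is needed only for counting. Put
\[
W=2kW_0+1=2^{O(k)}\log(nL).
\]

\begin{lemma}\label{lem:list}
In time $2^{O(k)}(nL)^{O(1)}$ we can compute a list $\mathcal L$ of pants decompositions, repetitions allowed, each with $c_\Gamma(T)\leq W$ and $c_\Gamma(E)\leq2^{O(k)}n$. If there is a solution, then $\mathcal L$ is nonempty and every shortest solution $x$ satisfies
\[
\sum_{\Gamma\in\mathcal L}c_\Gamma(x)\leq W|\mathcal L|.
\]
\end{lemma}

\begin{proof}
We maintain $y\in[0,1]^E$, initially $0$. In each round, put $\bar y=(y+\sum_iQ_i)/(2k)$ and choose an integer vector $a$ as follows.

If $\bar y(\delta(v))>3$ for some $v$, let $a\cdot x\leq b$ be the inequality $x(\delta(v))\leq2$. Otherwise apply Lemma~\ref{lem:lasso} to $\bar y$, and let $a\cdot x\leq b$ be the inequality it returns, if there is one. In both cases $\bar y$ violates the inequality by at least $1$. All $Q_i$ satisfy it, by Lemma~\ref{lem:nest} in the second case, so $y$ too violates it by at least $1$. Every shortest solution $x$ also satisfies it, and hence
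\[
a\cdot(y-x)-1\geq0.
\]
If Lemma~\ref{lem:lasso} returns lassos, apply Lemma~\ref{lem:pants} to $\bar y$, append the resulting $\Gamma$ to $\mathcal L$, and put $a=-c_\Gamma$. Both $c_\Gamma(T)$ and $c_\Gamma\cdot y$ are at most $2kW_0$, so in such a round
\[
a\cdot(y-x)-1\geq c_\Gamma(x)-W.
\]

Let $M=2^{O(k)}nL$ be an integer bounding the Euclidean norm of every possible $a$. End the round by replacing $y$ with $y-a/M^2$, with each coordinate truncated to $[0,1]$. Perform $2|E|M^2$ rounds.

Fix a shortest solution $x$. Truncation does not increase the distance to $x$, so the new vector $y'$ satisfies
\[
\|y'-x\|^2\leq\|y-x\|^2-\frac{2a\cdot(y-x)-1}{M^2}.
\]
The initial squared distance is at most $|E|$. Summing over the rounds shows that the average of $a\cdot(y-x)$ is at most $3/4$. So the sum of $a\cdot(y-x)-1$ over all rounds is negative. By the two bounds above, $\sum_{\Gamma\in\mathcal L}(c_\Gamma(x)-W)<0$.
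\end{proof}

\subsection{Pfaffians with a Connection}

A \emph{flat connection} over a commutative $\mathbf Q$-algebra assigns to each oriented curve in $\Sigma$ a $2\times2$ \emph{transport} matrix of determinant $1$. Transports multiply under concatenation and are invariant under homotopy with fixed ends. The transport around a closed curve is its \emph{holonomy}. We also give each terminal $z$ a vector $a_z$, and write $\langle a,b\rangle=a_1b_2-a_2b_1$.

A \emph{diagram} $D$ is a disjoint union, in $\Sigma$, of $k$ simple arcs that pair up the terminals in any way and any number of simple closed curves. Orient each arc according to the order $s_1,t_1,\ldots,s_k,t_k$ of its ends. Writing $M_P$ for the transport along $P$, put
\[
\val(D)=\prod_{\text{arcs $P$ from $z$ to $z'$}}\langle M_Pa_z,a_{z'}\rangle
\prod_{\text{closed curves $P$}}\tr M_P.
\]
This value is invariant under isotopy.

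A \emph{configuration} is a multiset of edges in which every terminal has degree $1$ and every other vertex has degree $0$ or $2$. It consists of $k$ paths, some cycles, and some doubled edges, all vertex-disjoint. Its paths and cycles form a diagram, whose value we also call the value of the configuration.

\begin{lemma}\label{lem:pf}
Given edge weights $w_e$ and the transports along the edges, we can write down a skew-symmetric matrix of order $2n-2k$ whose Pfaffian is
\[
\sum_X\epsilon_X\val(X)\prod_e w_e^{X(e)}.
\]
The sum is over all configurations. The sign $\epsilon_X=\pm1$ depends only on $X$, and is $1$ if $X$ is a solution.
\end{lemma}

\begin{proof}
Use anticommuting variables: a column $\psi_v=(\psi_{v1},\psi_{v2})$ for each nonterminal $v$, and one variable $\eta_z$ for each terminal $z$. Put $\psi_z=a_z\eta_z$ and $\omega_v=\psi_{v2}\psi_{v1}$. For $e=vv'$, put $\omega_e=\langle M\psi_v,\psi_{v'}\rangle$, where $M$ is the transport from $v$ to $v'$. On vectors that are linear in the variables, $\langle\cdot,\cdot\rangle$ is symmetric. Since $\det M=1$, it follows that $\omega_e$ does not depend on the direction of $e$.

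The coefficient of $\prod_i\eta_{s_i}\eta_{t_i}\prod_v\omega_v$ in $\exp(\sum_v\omega_v+\sum_ew_e\omega_e)$ is the Pfaffian of the quadratic form in the exponent. A term contributes to this coefficient only if its edges form a configuration and the unused vertices supply their factors $\omega_v$. For vectors $\phi,\chi$ linear in the variables, direct expansion gives
\[
\langle\phi,\psi_v\rangle\langle\psi_v,\chi\rangle=\omega_v\langle\phi,\chi\rangle,
\qquad
\langle M\psi_v,\psi_v\rangle=-\omega_v\tr M.
\]
Apart from its weights and factors $\omega_v$, a path $P$ from $z$ to $z'$ therefore contributes $\langle M_Pa_z,a_{z'}\rangle\eta_z\eta_{z'}$. A cycle $P$ contributes $-\tr M_P$, and a doubled edge contributes $-2/2!=-1$. Reordering the $\eta_z$ gives a further sign, and no reordering is needed for a solution.
\end{proof}

\subsection{A Connection Adapted to the Decomposition}

Fix a pants decomposition $\Gamma$. In this subsection and the next, $W\geq k$ is an arbitrary integer.

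Orient each $\gamma_j$ and give it a base point and two indeterminates $\lambda_j,\theta_j$. The base point of a hole is its terminal. The \emph{symbol} of $\gamma_j$ is $\lambda_j$, and the symbol of a hole is $1$. The \emph{basic binomials} are the expressions $\lambda_j^2-1$ and $\alpha_1^{\pm1}\alpha_2^{\pm1}\alpha_3^{\pm1}-1$, where $\alpha_1,\alpha_2,\alpha_3$ are the symbols of the boundary of a pair of pants. None is zero, since the three boundary curves are distinct and are not all holes. Let $R$ be the ring $\mathbf Q[\lambda_1^{\pm1},\ldots,\lambda_J^{\pm1}]$ with the basic binomials inverted.

For a pair of pants put
\[
A=\begin{pmatrix}\alpha_1&\kappa\\0&\alpha_1^{-1}\end{pmatrix},\qquad
B=\begin{pmatrix}\alpha_2&0\\1&\alpha_2^{-1}\end{pmatrix},\qquad
\kappa=(\alpha_3-\alpha_1\alpha_2)\Bigl(1-\frac1{\alpha_1\alpha_2\alpha_3}\Bigr).
\]
Then $\tr AB=\alpha_3+\alpha_3^{-1}$. Cut a fixed model pair of pants into a disc along two arcs, and let the transports across these arcs be $A$ and $B$. This gives a flat connection with boundary holonomies $A$, $B$, and $AB$, up to inversion. Copy it to our pair of pants, matching base points.

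Each boundary holonomy $M$ has an off-diagonal entry that is a unit of $R$. Hence $\langle v,Mv\rangle$ is a unit for a standard basis vector $v$. At the hole of $z$, put $a_z=(M-1)v$. This vector is fixed by $M$, so twisting a diagram around a hole does not change its value. At $\gamma_j$, the vectors $(M-\lambda_j^{-1})v$ and $(M-\lambda_j)v$ have eigenvalues $\lambda_j$ and $\lambda_j^{-1}$. Their determinant is the unit $(\lambda_j-\lambda_j^{-1})\langle v,Mv\rangle$. Dividing the second by this unit gives an eigenbasis of determinant $1$.

Call this basis $e_+,e_-$ on the left of $\gamma_j$ and $e'_+,e'_-$ on the right. Glue the two sides by
\[
e_+\mapsto\theta_je'_+,\qquad e_-\mapsto\theta_j^{-1}e'_-.
\]
This map has determinant $1$ and intertwines the two holonomies. We obtain a flat connection on $\Sigma$ over $R[\theta_1^{\pm1},\ldots,\theta_J^{\pm1}]$.

We now recall the Dehn--Thurston description of diagrams~\cite{PH}. An arc in a pair of pants is \emph{essential} if it does not cut off a disc. Given three numbers of endpoints with even sum, there is a system of disjoint essential arcs with these numbers on the three boundary curves. It is unique up to isotopies that may slide the endpoints.

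Consider $m\in\mathbf Z_{\geq0}^J$ with $|m|=\sum_jm_j\leq W$. Put $m_j$ endpoints on $\gamma_j$ and one on each hole, and suppose the sum is even in every pair of pants. Fix the corresponding arc systems. For $b\in\mathbf Z^J$, form the diagram $D_{m,b}$ by joining, in a collar of $\gamma_j$, each endpoint on the left to the endpoint $b_j$ positions further along on the right. Write $\bar m_j=\max(m_j,1)$, and call $(m,b)$ a \emph{type} if $0\leq b_j<\bar m_j$ for all $j$. There are $W^{O(k)}$ types. We can draw each $D_{m,b}$ and read off how it pairs the terminals.

\begin{lemma}\label{lem:type}
Let $D$ be isotopic to a diagram that crosses $\Gamma$ at most $W$ times. Then there are a type $(m,b)$ and integers $N_0,\ldots,N_J$ such that $D_{m,b}$ has the same pairing as $D$ and
\begin{equation}\label{eq:type}
\val(D)=2^{N_0}\prod_{j:\,m_j=0}(\lambda_j+\lambda_j^{-1})^{N_j}\cdot
\val(D_{m,b})\big|_{\theta_j\to\lambda_j^{N_j}\theta_j\text{ for all }j}.
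\end{equation}
The exponents $N_0$ and $N_j$ with $m_j=0$ are nonnegative, and vanish if $D$ has no closed curve.
\end{lemma}

\begin{proof}
Delete the contractible closed curves, each of which has trace $2$. Push inessential arcs across $\Gamma$, innermost first, which lowers the number of crossings. Let $m_j$ be the remaining number of crossings with $\gamma_j$.

A closed curve that now avoids $\Gamma$ is parallel to a boundary curve of its pair of pants. That boundary is not a hole, because the arc from the terminal must get out. So it is some $\gamma_j$, and $m_j=0$ because no essential arc fits between the two curves. Delete these closed curves too; their traces are $\lambda_j+\lambda_j^{-1}$.

Up to isotopy and twists around holes, what remains is $D_{m,b'}$ for some $b'\in\mathbf Z^J$. For $m_j>0$ write $b'_j=b_j+m_jN_j$ with $0\leq b_j<m_j$, and otherwise put $b_j=0$. Compared with $D_{m,b}$, every strand across $\gamma_j$ makes $N_j$ more full turns. This preserves the pairing and replaces $\theta_j$ by $\lambda_j^{N_j}\theta_j$.
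\end{proof}

Write $[\theta^m]f$ for the coefficient of $\prod_j\theta_j^{m_j}$ in $f$, and compare vectors coordinatewise.

\begin{lemma}\label{lem:top}
There is an integer $p=O(W)$ such that, for all types $(m,b)$ and $(m',b')$:
\begin{enumerate}
\item $U_m=[\theta^m]\val(D_{m,0})$ is a unit of $R$, and $[\theta^m]\val(D_{m,b})=\pm\lambda^bU_m$.
\item $[\theta^m]\val(D_{m',b'})=0$ unless $m\leq m'$.
\item $U_m^{-1}[\theta^m]\val(D_{m',b'})$ is a Laurent polynomial divided by a product of at most $p$ basic binomials.
\end{enumerate}
\end{lemma}

\begin{proof}
By homotopy invariance, we may evaluate every crossing of $\gamma_j$ at the base point. The transports in the two directions are
\[
v\mapsto\theta_j\langle v,e_-\rangle e'_++\theta_j^{-1}\langle e_+,v\rangle e'_-,
\qquad
v\mapsto\theta_j\langle e'_+,v\rangle e_-+\theta_j^{-1}\langle v,e'_-\rangle e_+.
\]
Each crossing contributes degree $\pm1$ in $\theta_j$, which proves the second claim.

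To obtain $\theta^m$ from $D_{m,b}$ we must take the first term at every crossing. The result is a product with one factor $\langle Mv,v'\rangle$ for each arc in a pair of pants. Here $M$ is the transport along the arc, and $v,v'$ are the eigenvectors $e_-$, $e'_+$, or $a_z$ belonging to its ends. In addition there is a sign, and a factor $\lambda_j$ each time a strand in the collar passes the base point of $\gamma_j$. The latter happens $b_j$ times in total. So the coefficient is $\pm\lambda^bU_m$.

We show that every arc factor is a unit. Give the symbols of its pair of pants nonzero complex values, keeping $1$ at holes, such that none of their basic binomials vanishes. Then $v$ and $v'$ are nonzero. Suppose $\langle Mv,v'\rangle=0$. Then all transports along the arc and the one or two boundary curves it meets preserve a common line. The arc is essential, so the pair of pants deformation retracts onto this union. Thus $A$ and $B$ have a common eigenvector. Its eigenvalue for $AB$ gives $\alpha_1^{\pm1}\alpha_2^{\pm1}\alpha_3^{\pm1}=1$, a contradiction. By the Nullstellensatz, the factor is a unit once these basic binomials are inverted.

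Up to signs, monomials, and renaming of symbols, the arc factors come from a fixed finite list. Indeed, the model has six isotopy classes of essential arcs and finitely many choices of holes and orientations, and sliding an endpoint around a boundary multiplies the factor by a monomial. Hence the inverse of an arc factor has a denominator consisting of $O(1)$ basic binomials. The same is true of the transport across a crossing. There are $|m|+k\leq2W$ arcs in $D_{m,0}$ and at most $W$ crossings in $D_{m',b'}$. This proves the third claim.
\end{proof}

\subsection{Sieving for the Prescribed Pairs}

\begin{lemma}\label{lem:sieve}
Let $\Gamma$ be a pants decomposition with $c_\Gamma(E)\leq2^{O(k)}n$, let $c\colon E\to\mathbf Z_{\geq0}$, and let $C\geq1$ and $W\geq k$ be integers. Suppose that the diagram of every configuration $X$ with $c(X)\leq C$ is isotopic to one crossing $\Gamma$ at most $W$ times. Then in time $W^{O(k)}(nLC)^{O(1)}$ we can decide whether there are solutions with $c(X)\leq C$, and compute their minimum length and how many of them attain it.
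\end{lemma}

\begin{proof}
Fix a length $l\leq nL$. Let $f=\sum\epsilon_X\val(X)$, summed over the configurations with $\ell(X)=l$ and $c(X)\leq C$. For each such $X$, fix a type $(m,b)$ and exponents as in Lemma~\ref{lem:type}, and define the Laurent polynomial
\[
g_X(u_1,\ldots,u_J)=2^{N_0}\prod_{j:\,m_j=0}(u_j+u_j^{-1})^{N_j}\prod_{j:\,m_j>0}u_j^{N_j}.
\]
Let $g_{m,b}$ be the sum of $\epsilon_Xg_X$ over those $X$ of type $(m,b)$.

It suffices to compute all numbers $g_{m,b}(1,\ldots,1)$. To see this, add them over the types that have the prescribed pairing. Only configurations with that pairing contribute to the sum. If such a configuration is not a solution, deleting its cycles and doubled edges gives a strictly shorter solution, and does not increase $c$. So the sum is zero when $l$ is below the minimum sought. At the minimum only solutions contribute, and each contributes $1$.

\medskip\noindent\emph{Folding the spirals.}
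The polynomials $g_{m,b}$ can have too many terms to compute. We study their restrictions $g_{m,b}(u^\beta)$, where $u^\beta=(u^{\beta_1},\ldots,u^{\beta_J})$ for a single indeterminate $u$. Put $d=pW+1$, and let $\beta$ range over the grid
\[
\mathcal B=\prod_{j=1}^J\bigl\{\,i(dW+1)^j:1\leq i\leq d\,\bigr\}.
\]
Its size and its coordinates are $W^{O(k)}$, and its points satisfy $\beta_j>W(\beta_1+\cdots+\beta_{j-1})$.

For each $m$ and each $\beta\in\mathcal B$, consider the algebra
\[
\mathcal A=\mathbf Q(u)[\lambda_1,\ldots,\lambda_J]\big/\bigl(\lambda_j^{\bar m_j}-u^{\beta_j}:1\leq j\leq J\bigr).
\]
It has the basis $\lambda^b$, with $0\leq b_j<\bar m_j$, over $\mathbf Q(u)$. Put $u=1+h$. Each choice of $\bar m_j$th roots of unity $\zeta_j$ gives a homomorphism
\[
\mathcal A\to\mathbf C((h)),\qquad\lambda_j\mapsto\zeta_j(1+h)^{\beta_j/\bar m_j}.
\]
The coordinates of an element of $\mathcal A$ are recovered from its images by a discrete Fourier transform and multiplication by units of $\mathbf C[[h]]$.

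A basic binomial maps to $\zeta(1+h)^\nu-1$ for a root of unity $\zeta$. Here $\nu\neq0$, since the term $\beta_j/\bar m_j$ with the largest index dominates the others. So each image is nonzero and vanishes at $h=0$ to order at most one. In particular, the basic binomials are units of the finite-dimensional algebra $\mathcal A$, and $R$ maps to $\mathcal A$.

Define $\Phi^\beta_{m,b}(f)\in\mathbf Q(u)$ as the $\lambda^b$-coordinate of the image of $U_m^{-1}[\theta^m]f$ in $\mathcal A$. Define
\[
\Phi^\beta_{m,b}(m',b')=\Phi^\beta_{m,b}\bigl(\val(D_{m',b'})\bigr)
\]
in the same way. By the last claim of Lemma~\ref{lem:top}, $\Phi^\beta_{m,b}(m',b')$ has a pole of order at most $p$ at $h=0$.

Suppose $X$ has type $(m',b')$ with $m'\geq m$. Let $\beta'$ be $\beta$ with the coordinates $j$ for which $m_j=0<m'_j$ replaced by zero. By~\eqref{eq:type}, in $\mathcal A$ we have
\[
[\theta^m]\val(X)=g_X(u^{\beta'})\,[\theta^m]\val(D_{m',b'}).
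\]
Indeed, if $m'_j>0$ the turns around $\gamma_j$ contribute $\lambda_j^{m_jN_j}$, which is $u^{\beta_jN_j}$ for $m_j>0$ and $1$ for $m_j=0$. If $m'_j=0$, then $m_j=0$ and $\lambda_j=u^{\beta_j}$. Summing over $X$ and using the first two claims of Lemma~\ref{lem:top}, we get
\begin{equation}\label{eq:tri}
\Phi^\beta_{m,b}(f)=\pm g_{m,b}(u^\beta)+
\sum_{\substack{(m',b')\\m'\geq m,\ m'\neq m}}\Phi^\beta_{m,b}(m',b')\,g_{m',b'}(u^{\beta'}).
\end{equation}
The sign is $\Phi^\beta_{m,b}(m,b)$, and $\beta'$ depends on $m$ and $m'$ as above.

\medskip\noindent\emph{Solving the system.}
The coefficient of $h^i$ in $g_{m,b}((1+h)^\beta)$ is a polynomial in $\beta\in\mathbf Z^J$ of degree at most $i$, because a monomial with exponent vector $N$ contributes $\binom{N\cdot\beta}{i}$. We compute these polynomials for all $i\leq p|m|$, in order of decreasing $|m|$.

When we reach $m$, every $g_{m',b'}(u^{\beta'})$ in~\eqref{eq:tri} is known modulo $h^{p|m|+p+1}$. Its multiplier has a pole of order at most $p$. Hence~\eqref{eq:tri} determines $g_{m,b}(u^\beta)$ modulo $h^{p|m|+1}$ for every $\beta\in\mathcal B$. The grid has $d>p|m|$ values in each coordinate, so interpolation gives the required polynomials in $\beta$. These can then be evaluated at the points $\beta'$ outside the grid in later steps. The coefficient of $h^0$ is $g_{m,b}(1,\ldots,1)$.

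\medskip\noindent\emph{Evaluation and cost.}
The multipliers in~\eqref{eq:tri} are computed directly from the diagrams $D_{m',b'}$. For the left side, note that the exponents of each $\theta_j$ in $f$ lie in $[-W,W]$ by~\eqref{eq:type}. We can therefore interpolate $[\theta^m]f$ from the values of $f$ at $\theta\in\{1,\ldots,2W+1\}^J$.

To obtain one such value in $\mathcal A$, compute the Pfaffian of Lemma~\ref{lem:pf} over $\mathcal A[\sigma,\tau]$ with $w_e=\sigma^{\ell(e)}\tau^{c(e)}$, taking $w_e=0$ if $c(e)>C$. Then add the coefficients of $\sigma^l\tau^i$ for $i\leq C$. This discards the configurations with $c(X)>C$ before we interpolate in $\theta$, so their possibly large degrees in $\theta$ do no harm.

The dimension of $\mathcal A$ and the degrees $\beta_j$ are $W^{O(k)}$. Inverses in $\mathcal A$ are found by linear algebra over $\mathbf Q(u)$. The transport along an edge is a product of $2^{O(k)}n^{O(1)}$ of the matrices defined above. After clearing denominators, we use the division-free Pfaffian algorithm of~\cite{MSV}, which has polynomial size and degree. All degrees and bit lengths are then bounded by $W^{O(k)}(nLC)^{O(1)}$. There are $W^{O(k)}$ choices of $m$, $\beta$, and $\theta$. Finally, for each $l$, the recursion above is a block triangular rational linear system with $W^{O(k)}$ unknowns and entries of the same bit length. This gives the stated time.
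\end{proof}

\subsection{Algorithm}

Let $W=2kW_0+1$ again.
\begin{enumerate}
\item Compute the list $\mathcal L$ of Lemma~\ref{lem:list}.
\item For each $\Gamma\in\mathcal L$, apply Lemma~\ref{lem:sieve} with $c=c_\Gamma$ and $C=W$.
\item Return the least length found. If none is found, report that there is no solution.
\end{enumerate}

The hypothesis of Lemma~\ref{lem:sieve} holds because a configuration with $c_\Gamma(X)\leq W$ itself crosses $\Gamma$ at most $W$ times. Every length found in row 2 is the length of a solution. By Lemma~\ref{lem:list}, a shortest solution has $c_\Gamma(X)\leq W$ for at least one $\Gamma\in\mathcal L$. So row 3 returns the optimum.

To find the paths, go through the edges of the input graph and delete each one whose removal leaves the optimum unchanged. The edges that remain form a shortest solution.

\subsection{Runtime Analysis}

The list has $2^{O(k)}(nL)^{O(1)}$ entries, and each costs $W^{O(k)}(nL)^{O(1)}$ time. For $a\geq1$ and $N\geq1$ we have $\ln N\leq aN^{1/a}$, and hence
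\begin{equation}\label{eq:log}
(\ln N)^a\leq a^aN.
\end{equation}
Since $W=2^{O(k)}\log(nL)$, this gives $W^{O(k)}\leq2^{O(k^2)}nL$. The edge deletions cost another factor $|E|$. Thm.~\ref{thm:find} follows.

\section{Counting Result}

We turn to Thm.~\ref{thm:count}. Different shortest solutions may be detected by different members of $\mathcal L$, so we cannot simply add the counts. We arrange instead that one call to Lemma~\ref{lem:sieve} sees them all. The following count of isotopy classes is in the style of Schrijver's enumeration~\cite{Sc}.

\begin{lemma}\label{lem:classes}
In time polynomial in its total size, the list $\mathcal L$ can be partitioned into at most $H=W^{O(k)}$ classes so that the decompositions in each class are isotopic in $\Sigma$.
\end{lemma}

\begin{proof}
The leaves of $T$ are the $2k$ terminals. So $T$ has fewer than $4k$ \emph{branches}, meaning maximal paths whose inner vertices have degree two in $T$. Cutting $\Sigma$ along $T$ gives a disc. Its boundary consists of the hole boundaries and two \emph{sides} for each branch. Every curve of a pants decomposition separates terminals, and so meets $T$. Thus each $\Gamma\in\mathcal L$ becomes a system of at most $W$ disjoint chords of the disc.

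While some chord has both ends on the same side, push an innermost such chord across its branch. This is an isotopy that removes two crossings with $T$. At the end, record the number of chords between each pair of sides.

The record determines $\Gamma$ up to isotopy. Disjointness determines the order of the chords along each side, and the endpoints on the two sides of a branch are matched in order. The pairs of sides with a nonzero entry form an outerplanar graph on fewer than $8k$ vertices, so there are fewer than $16k$ such pairs. The number of records is therefore at most $H=(64k^2(W+1))^{16k}$. Group the decompositions by their records.
\end{proof}

If $\mathcal L$ is empty, the count is zero. Otherwise let $\mathcal C$ be a largest class, so that $|\mathcal C|\geq|\mathcal L|/H$. Choose $\Gamma\in\mathcal C$ and put
\[
c=\sum_{\Gamma'\in\mathcal C}c_{\Gamma'},\qquad C=W|\mathcal L|.
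\]
By Lemma~\ref{lem:list}, every shortest solution $X$ has $c(X)\leq C$.

Conversely, any configuration with $c(X)\leq C$ crosses some $\Gamma'\in\mathcal C$ at most $C/|\mathcal C|\leq HW$ times. An isotopy of $\Sigma$ that takes $\Gamma'$ to $\Gamma$ takes the diagram of this configuration to one crossing $\Gamma$ at most $HW$ times. So Lemma~\ref{lem:sieve} applies with $HW$ in place of $W$, and returns the exact number of shortest solutions.

We have $C=2^{O(k)}(nL)^{O(1)}$. By~\eqref{eq:log}, the running time is
\[
(HW)^{O(k)}(nLC)^{O(1)}=W^{O(k^2)}(nL)^{O(1)}=2^{O(k^3)}(nL)^{O(1)},
\]
which proves Thm.~\ref{thm:count}.

\end{document}
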